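\documentclass[a4paper,10pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{sa}[thm]{Standing Assumption}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{open}[thm]{Open Question}

\newcommand{\gm}{\Gamma}
\newcommand{\G}{\mathbf{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\pf}{{\bf\emph{Proof:}} }
\newcommand{\pfof}[1]{{\bf\emph{Proof of #1:}} }

\title{\bf Hecke pairs of $S$-arithmetic groups: the Margulis--Zimmer conjecture, including the purely non-archimedean case}
\author{Claude}
\date{Autonomous unpublished manuscript}

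\begin{document}
\maketitle

\begin{abstract}
We determine all Hecke pairs $(\gm,\Lambda)$ in which $\gm$ is an $S$-arithmetic group of higher rank over a number field: $\Lambda$ is finite or $S'$-arithmetic for some $S'\subseteq S$. This proves the Margulis--Zimmer conjecture in characteristic zero. Nothing is assumed at the archimedean places, so cocompact lattices in $p$-adic groups are included. Over function fields we obtain the same result when no place in $S$ has rank one. One of our constructions resembles Palma's passage to a limit over finite intersections of conjugates of a Hecke subgroup \cite{Pa}.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The aim of this article is to classify the Hecke pairs whose ambient group is an $S$-arithmetic group of higher rank.

A subgroup $\Lambda$ of a group $\gm$ is a \emph{Hecke subgroup}, or a \emph{commensurated} subgroup, if $[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]<\infty$ for all $\gamma\in\gm$. One then calls $(\gm,\Lambda)$ a \emph{Hecke pair}. Normal subgroups are the first examples. Arithmetic supplies others, such as $SL_n(\mathbb Z)$ inside $SL_n(\mathbb Z[1/p])$.

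More generally, let $\G$ be a simply connected, absolutely almost simple group over a global field $k$. Let $S$ be a set of places containing the set $V_\infty$ of archimedean places, and let $\gm\subseteq\G(k)$ be \emph{$S$-arithmetic}, i.e.\ commensurable with $\G(\OO_S)$. Its $S'$-arithmetic subgroups, for $V_\infty\subseteq S'\subseteq S$, are Hecke subgroups. In the late 1970s Margulis and Zimmer conjectured that there are no other infinite Hecke subgroups when
\begin{align}\label{rank}
\sum_{v\in S}\operatorname{rank}_{k_v}\G\;\geq\;2\,.
\end{align}
This refines Margulis' normal subgroup theorem. We follow the formulation in \cite{SW}.

Venkataramana \cite{Ve} proved the conjecture for $\G(\mathbb Z)$ in $\mathbb Q$-rank at least two. Shalom and Willis \cite{SW} proved it for Chevalley groups over number fields whose integral points have higher rank. Recently Shalom, Venkataramana and Willis \cite{SVW} treated all non-cocompact irreducible lattices in real groups of higher rank, and the $S$-arithmetic groups above them. None of these lattices is cocompact, a gap stressed in the problem list \cite{CM}. For cocompact lattices there are the results of Fisher, Mj and van Limbeek \cite{FML}, which assume that $\Lambda$ is normal in a smaller lattice, and the conditional results of \cite{BFML}.

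We prove the conjecture for every number field and every $S$ (Theorem \ref{main}). In particular we allow $\G$ to be anisotropic at all archimedean places. In that case the group of integral points is finite, and $\gm$ has no unipotent elements and no non-compact real factor. We also prove the conjecture over function fields, provided no place in $S$ has rank one. It follows that in a lattice of a simple group of higher rank over \emph{any} local field, every Hecke subgroup is finite or of finite index.

One of our constructions resembles the following idea in Palma's work on crossed products by Hecke pairs. An object attached to $\Lambda$ usually carries no action of $\gm$, but the action appears once one takes a limit over all finite intersections of conjugates of $\Lambda$. In \cite{Pa} this limit produces the algebra from which regular representations are built. In Section \ref{limits} we intersect the conjugates that lie near a ray in the ambient group $G$, and let the neighbourhood of the ray grow. The limit is invariant under a whole parabolic subgroup, even though that subgroup is not amenable. It still records the exponential growth rate of the indices $[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]$ along the ray.

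At a non-archimedean place this growth rate can be positive, as $SL_n(\mathbb Z)\subseteq SL_n(\mathbb Z[1/p])$ shows. The main step, in Section \ref{shortcuts}, is that $\Lambda$ must be bounded at a place where the normalized rate is positive and largest. Otherwise the elements of $\Lambda$ provide shortcuts along the ray, and a second moment argument shows that there are too many of them.

When all the rates vanish we obtain a unitary representation with a slowly decaying coefficient. Section \ref{representations} deals with these without assuming property (T). The conjecture is proved in Section \ref{conjecture}, and Section \ref{towards} explains what remains open in positive characteristic.

\section{Preliminaries}

We collect here our notation and the known results on which the proofs rest.

\subsection{Totally disconnected groups}

Let $N$ be a second countable, totally disconnected, locally compact group. For a compact subgroup $K'$ and an open subgroup $K''$ we put
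\[
\ell(K',K''):=\log[K':K'\cap K'']\,.
\]
This is increasing in $K'$, and it satisfies the triangle inequality on compact open subgroups. For a closed subgroup $Q$ with Haar measure $m_Q$, and compact open subgroups $K',K''$, we put
\[
\beta_Q(K',K''):=\log\frac{m_Q(Q\cap K')}{m_Q(Q\cap K'')}=\ell(Q\cap K',K'')-\ell(Q\cap K'',K')\,.
\]
Thus $\beta_Q(K',K'')+\beta_Q(K'',K''')=\beta_Q(K',K''')$, and
\begin{align}\label{betabound}
-\ell(K'',K')\leq\beta_Q(K',K'')\leq\ell(K',K'')\,.
\end{align}

We give the set of closed subgroups its compact metrizable Chabauty topology. Decreasing sequences converge to their intersection, and increasing ones to the closure of their union. The number $\beta_Q(K',K'')$ is continuous in $Q$, because it depends only on which of finitely many compact open cosets meet $Q$.

A locally compact group is \emph{locally elliptic} if every compact subset lies in a compact subgroup. We use two results of Platonov (see \cite[Section 4.D]{CH}). First, every closed subgroup of the closure of an increasing union of compact subgroups is locally elliptic. Secondly, $N$ has a largest closed normal locally elliptic subgroup $\Rad(N)$, and $\Rad(N/\Rad(N))$ is trivial.

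\subsection{$S$-arithmetic groups}

\begin{sa}\label{standing}
Until Section \ref{conjecture}, the set $S$ is finite and satisfies (\ref{rank}), and $\gm$ is $S$-arithmetic. If $k$ has positive characteristic, then $\operatorname{rank}_{k_v}\G\neq1$ for all $v\in S$.
\end{sa}

Let $I\subseteq S$ be the set of places where $\G$ is isotropic. Put $G_v:=\G(k_v)$ and $G:=\prod_{v\in I}G_v$. We use the following facts, for which \cite{Ma} is a general reference.
\begin{itemize}
\item $\gm$ is a finitely generated lattice in $G$ and is Zariski dense in $\G$. Proper normal subgroups of $G_v$ are central. By strong approximation $\gm$ projects densely to every proper subproduct of $G$.
\item (Normal subgroup theorem.) Every infinite normal subgroup of $\gm$ has finite index. In particular, finite index subgroups of $\gm$ have finite abelianization.
\item (Howe--Moore \cite{HM}.) If no factor of a subproduct of $G$ has a nonzero fixed vector in a unitary representation of that subproduct, then the coefficients vanish at infinity.
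\end{itemize}

Fix an embedding $\G\subseteq\mathbf{SL}_n$. Let $\|\cdot\|$ be the maximum over $v\in I$ of the operator norms, and define
\[
|g|:=\log(1+\|g-1\|)+\log(1+\|g^{-1}-1\|)\,,\qquad B(t):=\{g\in G:|g|\leq t\}\,.
\]
This is a proper symmetric length function which induces the topology of $G$. It satisfies
\begin{align}\label{conj}
|ghg^{-1}|\leq e^{|g|}\,|h|\,.
\end{align}
In $G$ and in its subproducts, the volume of $B(t)$ is bounded below by a multiple of a power of $t$ for $t\leq1$. In any closed unimodular subgroup, including $\gm$, the Haar measure of $B(t)$ grows at most exponentially. By the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}, the word length of $\gamma\in\gm$ is at most a constant times $1+|\gamma|$.

Let $X:=\gm\backslash G$, with invariant probability measure $m$, and normalize the Haar measure of $G$ accordingly. We identify functions on $X$ with left $\gm$-invariant functions on $G$, and write $(h\phi)(x):=\phi(xh)$. We give $X$ the metric $d(x,x'):=\min\{|h|:x'=xh\}$ and put $r(x):=d(\gm,x)$. The norm $\|\phi\|_\Lip$ is the sum of $\sup|\phi|$ and the Lipschitz constant. It is submultiplicative, and $\|h\phi\|_\Lip\leq e^{|h|}\|\phi\|_\Lip$ by (\ref{conj}).

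Choose a maximal split torus $A=\prod A_v$ and a minimal parabolic subgroup $P_{\min}\supseteq A$ of $G$. Let $U^-$ be the unipotent radical of the opposite parabolic. For each simple root $\alpha$ of a factor $G_v$, choose $b_\alpha\in A_v$ with $|\alpha(b_\alpha)|_v>1$ on which the other simple roots are trivial. There are at least two simple roots, by (\ref{rank}). We write $A^+$ for the monoid generated by the $b_\alpha$. For $a\in A$, let $e^{\rho(a)}$ be the factor by which $u\mapsto a^{-1}ua$ expands the Haar measure of $U^-$. The following are standard.
\begin{itemize}
\item $G=DA^+D$ for a compact symmetric set $D$, and $|\prod b_\alpha^{n_\alpha}|$ is comparable to $\sum n_\alpha$.
\item For $u$ and $p$ in compact subsets of $U^-$ and $P_{\min}$, the elements $aua^{-1}$ and $a^{-1}pa$ are bounded uniformly in $a\in A^+$.
\item Multiplication is a homeomorphism from $U^-\times P_{\min}$ onto an open set, the \emph{big cell}. For fixed $t>0$ the volume of $B(t)\cap aB(t)a^{-1}$ is comparable to $e^{-\rho(a)}$, uniformly in $a\in A^+$.
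\end{itemize}

\subsection{Spectral gap}

Let $\sigma$ be the representation of $G$ on the space $L^2_0(X)$ of functions of mean zero. We write $\reg$ for regular representations.

\begin{prop}\label{gap}
We have:
\begin{itemize}
\item[i)] Every closed non-amenable subgroup $L\subseteq G$ carries a probability measure $\mu=\check\nu*\nu$, with continuous compactly supported density, such that $\|(\sigma\otimes\tau)(\mu)\|\leq\kappa$ for some $\kappa<1$ and all unitary representations $\tau$ of $L$.
\item[ii)] If $E,E'\subseteq X$ satisfy $m(Eh\cap E')=0$ for all $h$ in the support of $\mu^{*n}$, then $m(E)m(E')\leq\kappa^{2n}$. In particular $m\{r>t\}$ decays exponentially in $t$.
\item[iii)] There are $C,\theta>0$ such that for all $h\in G$ and all bounded Lipschitz functions $\phi,\psi$,
\[
\Big|\int(h\phi)\,\psi\,dm-\int\phi\,dm\int\psi\,dm\Big|\leq Ce^{-\theta|h|}\|\phi\|_\Lip\|\psi\|_\Lip\,.
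\]
\end{itemize}
\end{prop}

\pf These statements are known, and we recall their derivation. No $G_v$ has nonzero fixed vectors in $\sigma$, by density of the projections of $\gm$. No $G_v$ has almost invariant vectors either. In positive characteristic this is property (T). In characteristic zero it is Clozel's theorem \cite{Cl} when $\gm=\gm_0:=\G(\OO_S)$.

It then suffices to treat a subgroup $\gm$ of finite index $j$ in $\gm_0$ (compare \cite{KM}). View $L^2(X)$ as the sections of a Hermitian bundle of rank $j$ over $\gm_0\backslash G$. If there were almost invariant vectors in $\sigma$, there would be $j+1$ orthonormal ones, since there are no fixed ones. The pointwise norms of their linear combinations would be almost invariant on $\gm_0\backslash G$, hence almost constant. By polarization some fibre would contain $j+1$ almost orthonormal vectors, which is impossible.

If no factor of $G$ has almost invariant vectors in a unitary representation, then some tensor power of it is weakly contained in $\reg_G$ (see \cite{Co}, \cite{HM}, \cite[Chapter 5]{GN}). Let $\sigma^{\otimes d}$ be such a power. Following Nevo \cite{Ne}, apply Jensen's inequality to the $2d$-th power of the modulus of a coefficient. For every probability measure $\mu$ on $L$ this gives
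\[
\|(\sigma\otimes\tau)(\mu)\|\leq\|\reg_L(\mu)\|^{1/2d}\,,
\]
which proves $i)$. Under the hypothesis of $ii)$ we have
\[
0=\int m(Eh\cap E')\,d\mu^{*n}(h)\geq m(E)m(E')-\kappa^n\sqrt{m(E)m(E')}\,.
\]
For $iii)$, average $\phi$ and $\psi$ against the normalized Haar measure $\eta_\varepsilon$ of $B(\varepsilon)$. This changes them by at most $\varepsilon$ times their Lipschitz norms. By positivity and the exponential decay of the Harish-Chandra function, $\|\reg_G(\eta_\varepsilon*\delta_h*\eta_\varepsilon)\|\leq C\varepsilon^{-C}e^{-|h|/C}$ for some $C$. Now take $\varepsilon$ to be a small power of $e^{-|h|}$. \qed

\section{Limits of intersections of conjugates}\label{limits}

In this section and the next, $\gm$ acts by automorphisms on a second countable, totally disconnected, locally compact group $N$, and $K\subseteq N$ is a compact open subgroup. The action preserves the Haar measure, since $\gm$ has finite abelianization. Hence $\ell$ is symmetric on the subgroups $\gamma K$.

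Choose a Borel map $g\mapsto\gamma_g$ from $G$ to $\gm$ with $\gamma_{\gamma g}=\gamma\gamma_g$ and $|\gamma_g^{-1}g|=r(g)$. For $x=\gm g$ and $h\in G$ we put
\[
K_g:=\gamma_gK\,,\qquad \ell(x,h):=\ell(K_g,K_{gh})\,,\qquad \bar\ell(h):=\int_X\ell(x,h)\,dm(x)\,.
\]
We have $\ell(x,hh')\leq\ell(x,h)+\ell(xh,h')$. The Lubotzky--Mozes--Raghunathan theorem gives
\begin{align}\label{lmr}
\ell(x,h)\leq C(1+|h|+r(x))\,.
\end{align}
So $\ell(\cdot,h)\in L^2(X)$ by Proposition \ref{gap} $ii)$, and $\bar\ell$ is subadditive and locally bounded.

\begin{df}
The \emph{mean scale} of $h\in G$ is $s(h):=\lim_n\bar\ell(h^n)/n$.
\end{df}

Fix a simple root $\alpha$ and put $b:=b_\alpha$. This element is ergodic on $X$. By Kingman's subadditive ergodic theorem, $\ell(\cdot,b^n)/n\to s(b)$ in $L^1(X)$. The group
\[
P:=\{p\in G:\ \sup\nolimits_{n\geq0}|b^{-n}pb^n|<\infty\}
\]
is a maximal parabolic subgroup containing $P_{\min}$. Its Levi subgroup $L$ is the centralizer of $b$. Since there is another simple root, $L$ is not amenable.

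\subsection{The limit subgroups}

\begin{df}
For an integer $R\geq1$ and $g\in G$ we define
\[
K^R_g:=\bigcap_{\gamma\in\gm,\ |\gamma^{-1}g|\leq R}\gamma K\,,\qquad
Q^R_g:=\overline{\bigcup_{i\geq0}\ \bigcap_{n\geq i}K^R_{gb^n}}\,,\qquad
Q_g:=\bigcap_{R\geq1}Q^R_g\,.
\]
An empty intersection is understood to be $N$.
\end{df}

Our goal is to show that the last limit gains invariance under $P$ and loses none of the mean scale.

\begin{thm}\label{limit}
The map $g\mapsto Q_g$ is Borel and has the following properties.
\begin{itemize}
\item[i)] $Q_{\gamma gp}=\gamma Q_g$ for all $\gamma\in\gm$, $g\in G$ and $p\in P$.
\item[ii)] $Q_g$ is locally elliptic for almost every $g$.
\item[iii)] $\int_X\beta_{Q_g}(K_{gb},K_g)\,dm=s(b)$.
\end{itemize}
\end{thm}

\begin{rem}
For a single automorphism, Willis' scale \cite{Wi} is both a growth rate of indices \cite{Mo} and a module on the closure of a contraction group \cite{BaW}. Part $iii)$ is an ergodic version of this equality.
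\end{rem}

\begin{lemma}\label{entropy}
Let $g\mapsto W_g$ be a measurable $\gm$-equivariant family of compact open subgroups such that $\ell(W_g,W_{gb})$ and $\ell(W_{gb},W_g)$ are integrable on $X$. Let $Q'_g$ be the closure of $\bigcup_i\bigcap_{n\geq i}W_{gb^n}$. Then
\[
\int\beta_{Q'_g}(W_{gb},W_g)\,dm=\lim_n\frac1n\int\ell(W_{gb^n},W_g)\,dm\,.
\]
\end{lemma}

\pf Write $W_n:=W_{gb^n}$, and $W_F:=\bigcap_{n\in F}W_n$ for an interval $F$. Put
\[
d_n:=\int\ell(W_n,W_0)\,dm\,,\qquad e_n:=\int\ell(W_{[n,\infty)},W_0)\,dm\;\leq\; d_n\,.
\]
Since $W_{[n,\infty)}$ is compact,
\[
\beta_{W_{[n,\infty)}}(W_1,W_0)=\ell(W_{[n,\infty)},W_0)-\ell(W_{[n,\infty)},W_1)\,.
\]
The integral of this function is $e_n-e_{n-1}$. By (\ref{betabound}) and dominated convergence it tends to the left hand side of the lemma, and so does $e_n/n$. It remains to prove that $d_n-e_n=o(n)$.

The numbers $h_j:=\int\ell(W_{[1,j]},W_0)\,dm$ decrease to $e_1$. Adding one subgroup at a time and using invariance of $m$, we get
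\[
\int\log[W_n:W_{[0,n]}]\,dm=\sum_{j=1}^nh_j\,,\qquad
\int\log[W_{[n,\infty)}:W_{[0,\infty)}]\,dm=ne_1\,.
\]
Intersecting with a subgroup cannot increase an index, so
\[
[W_{[n,\infty)}\cap W_0:W_{[0,\infty)}]\leq[W_n\cap W_0:W_{[0,n]}]\,.
\]
Integrating the logarithm gives $ne_1-e_n\leq\sum_{j\leq n}h_j-d_n$. Hence $d_n-e_n\leq\sum_{j\leq n}(h_j-e_1)=o(n)$. \qed\\

\pfof{Theorem \ref{limit}} The map is Borel because it is obtained from Borel maps by monotone limits. It is clearly $\gm$-equivariant. If $|b^{-n}pb^n|\leq t$ for all $n\geq0$, with $t$ an integer, then $K^{R+t}_{gpb^n}\subseteq K^R_{gb^n}$. So $Q_{gp}\subseteq Q_g$, and using $p^{-1}$ we obtain $i)$. Almost every forward $b$-orbit visits $\{r\leq R\}$ infinitely often. Then $Q_g^R$ is the closure of an increasing union of compact subgroups, which gives $ii)$.

For $iii)$, fix $R$ and put $W_g:=K^R_{gb^n}$, where $n\geq0$ is least with $r(gb^n)\leq R$. Then $Q'_g=Q^R_g$. If $r(g)>R$ we have $W_g=W_{gb}$. If $r(g)\leq R$, then $K^R_g$ has bounded index in $K_g$. In that case $\ell(W_g,W_{gb})$ and $\ell(W_{gb},W_g)$ are at most
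\[
C_R+\sum_{0\leq i<t(x)}\ell(xb^i,b)\,,
\]
where $t(x)$ is the return time of $x=\gm g$ to $\{r\leq R\}$. This is integrable over $\{r\leq R\}$ by Kac's formula, so Lemma \ref{entropy} applies.

We may replace $W$ by $K$ on both sides of its conclusion, keeping $Q^R_g$. On the left, the integrand changes by $w(gb)-w(g)$, where $w(g):=\beta_{Q^R_g}(W_g,K_g)$. An integrable coboundary of a measurable function has mean zero, by the ergodic theorem. On the right, $\ell(W_{gb^n},W_g)/n$ and $\ell(K_{gb^n},K_g)/n$ converge in $L^1$ by Kingman's theorem. Their difference tends to zero in measure by the triangle inequality. We conclude that
\[
\int\beta_{Q^R_g}(K_{gb},K_g)\,dm=s(b)\,.
\]
Finally let $R\to\infty$, using (\ref{betabound}) and dominated convergence. \qed

\subsection{The associated potential}

Put $V:=L\cap U^-$. For $a\in A$, let $e^{\rho_L(a)}$ be the factor by which $u\mapsto a^{-1}ua$ expands the Haar measure of $V$, and put $\rho_P:=\rho-\rho_L$. Note that $\rho_L(b)=0$. The next proof uses a familiar argument for cocycles of commuting actions (compare \cite{KS}, \cite{Sh}).

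\begin{prop}\label{potential}
There are a real function $f\in L^2(X)$ and a continuous homomorphism $\chi:P\to\mathbb R$ with the following properties.
\begin{itemize}
\item[i)] For each $p\in P$ and almost every $x$,
\[
f(x)\leq f(xp)+\ell(x,p)-\chi(p)\,.
\]
\item[ii)] $\chi=\frac{s(b)}{\rho(b)}\,\rho_P$ on $A$.
\item[iii)] There is $\vartheta>0$ such that for every compact $\Omega\subseteq X$ and all $t>0$,
\[
m\{x\in\Omega:f(x)\leq-t\}\leq C_\Omega\, e^{-\vartheta t}\,.
\]
\end{itemize}
\end{prop}

\pf Put $c(\gm g,p):=\beta_{Q_g}(K_{gp},K_g)$. By Theorem \ref{limit} $i)$ we have $c(x,pp')=c(x,p)+c(xp,p')$. Moreover $|c(x,p)|\leq\ell(x,p)$. As $p\to1$ this tends to zero in measure, and hence in $L^2$ by (\ref{lmr}). Therefore $\chi(p):=\int c(x,p)\,dm$ is a continuous homomorphism, and
\[
p\star\phi:=\sigma(p)\phi+c(\cdot,p)-\chi(p)
\]
is a continuous affine isometric action of $P$ on the real space $L^2_0(X)$.

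Take $\mu$ on $L$ as in Proposition \ref{gap}. The map $\phi\mapsto\int h\star\phi\,d\mu(h)$ is a strict contraction which commutes with $b$. Its unique fixed point $f$ is therefore fixed by $b$. By ergodicity $b$ has no other fixed point, so $L$ fixes $f$. For $u$ in the unipotent radical of $P$,
\[
\|u\star f-f\|=\|(b^{-n}ub^n)\star f-f\|\longrightarrow0\,.
\]
Thus $P$ fixes $f$. This means that $f(x)-f(xp)=c(x,p)-\chi(p)$, and $i)$ follows.

The continuous homomorphisms $A\to\mathbb R$ invariant under the Weyl group of $L$ form a line, because $P$ is maximal. This line contains $\chi|_A$ and $\rho_P$. Since $\chi(b)=s(b)$ by Theorem \ref{limit}, we get $ii)$.

For $iii)$, choose $t_0$ so that $E':=\{f\geq-t_0\}$ has measure at least $1/2$. For $h$ in the support of $\mu^{*n}$, (\ref{lmr}) gives $|f(xh)-f(x)|\leq C(n+r(x))$ almost everywhere. Hence Proposition \ref{gap} $ii)$ applies to $E:=\Omega\cap\{f\leq-t\}$ and $E'$ whenever $C(n+\max_\Omega r)<t-t_0$. The resulting exponent does not depend on $\Omega$. \qed

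\section{Shortcuts}\label{shortcuts}

This section contains the main step of the proof. We put
\[
c_*:=\max_\alpha\frac{s(b_\alpha)}{\rho(b_\alpha)}\,.
\]

\begin{thm}\label{bounded}
Suppose that $c_*>0$ and that the maximum is attained at a simple root $\alpha$ of $G_v$. Then every Zariski dense subgroup $\Lambda\subseteq\gm$ which leaves $K$ invariant is bounded in $G_v$.
\end{thm}

We use $b,P,L,V,f,\chi$ from Section \ref{limits} for this root $\alpha$, so that $\chi=c_*\rho_P$ on $A$. We assume throughout the section that $\Lambda$ is unbounded in $G_v$.

Let us describe the argument first. An element of $\Lambda$ gives a long segment on which $\ell$ is bounded, and so it forces $f$ to be very negative on a small set. We join $J$ such segments, separated by typical ones, and then spread the resulting set along $V$. The value of $-f$ grows linearly in $J$. The exponent in the lower bound for the measure does not depend on $J$. This will contradict Proposition \ref{potential} $iii)$.

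\begin{lemma}\label{short}
There are $\delta,C>0$ and a compact set $\Omega\subseteq X$ with the following property. For every large integer $R$ there are $a\in A^+$, a compact set $Y\subseteq X$ and a function $\phi$ on $X$ such that
\begin{itemize}
\item[i)] $|a|\leq R$ and $\rho_P(a)\geq\delta R$;
\item[ii)] $Y\cup Ya\subseteq\Omega$, and $\ell(x,a)\leq C$ for $x\in Y$;
\item[iii)] $m(Y)\geq C^{-1}e^{\delta R-\rho(a)}$;
\item[iv)] $1_{Ya}\leq\phi\leq1$, $\int\phi\,dm\leq Cm(Y)$ and $\|\phi\|_\Lip\leq2e^R$.
\end{itemize}
\end{lemma}

\pf Take a non-trivial absolutely irreducible representation of $\G$ over a finite extension of $k_v$. The image of $\Lambda$ is unbounded and spans the matrix algebra, so its traces are unbounded. Hence some $\lambda_0\in\Lambda$ has an eigenvalue of modulus greater than one, and the $v$-component of $\lambda_0^n$ has length growing linearly in $n$. As $\Lambda$ is Zariski dense and not torsion, it contains a free group of rank two \cite{Ti}.

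For each of the $2^n$ positive words $w$ of length $n$ in its generators, one of $w$ and $\lambda_0^nw$ has $v$-component at least half as long as that of $\lambda_0^n$. We obtain at least $2^{n-1}$ elements $\lambda$ with $|\lambda|\leq C'n$ and $|\lambda_v|\geq n/C'$, for a constant $C'$.

The number of $a\in A^+$ with $|a|\leq R$ is polynomial in $R$. Also $\rho_P\geq0$ on $A^+$, and $\rho_P(b_{\alpha'})>0$ for every simple root $\alpha'$ of $G_v$, because the highest root of $G_v$ contributes to $\rho_P$. Take $n$ to be about a small multiple of $R$ and use $G=DA^+D$. For some fixed $\delta>0$ we find $a$ satisfying $i)$ such that $\Sigma:=\Lambda\cap DaD$ has at least $e^{\delta R}$ elements.

For $\lambda\in\Sigma$ write $\lambda=d_\lambda ad'_\lambda$ with $d_\lambda,d'_\lambda\in D$, and put
\[
F_\lambda:=d_\lambda\big(B(1)\cap aB(1)a^{-1}\big)\,.
\]
Let $Y$ be the image of $\bigcup_\lambda F_\lambda$ in $X$. If $g\in F_\lambda$, then both $g$ and $\lambda^{-1}ga$ lie in the compact set $DB(1)$. Since $\lambda K=K$, this gives $ii)$. It also shows that the sets $F_\lambda$ cover $Y$ with bounded multiplicity. So $m(Y)$ is comparable to $|\Sigma|e^{-\rho(a)}$, which gives $iii)$.

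By (\ref{conj}), the set $F_\lambda aB(e^{-R})$ lies in $d_\lambda\big(B(2)\cap aB(2)a^{-1}\big)a$. Hence the $e^{-R}$-neighbourhood of $Ya$ has measure at most a constant times $m(Y)$. The function $\phi:=\max\{0,1-e^Rd(\cdot,Ya)\}$ satisfies $iv)$. \qed

\begin{lemma}\label{glue}
For every compact $\Omega'\subseteq X$ there is $C>0$ with the following property. For all measurable $E_1,E_2\subseteq\Omega'$ there are $u\in U^-$ and $p\in P_{\min}$, both in $B(C)$, such that
\[
m(E_1up\cap E_2)\geq C^{-1}m(E_1)m(E_2)\,.
\]
\end{lemma}

\pf Given $g,g'\in G$, Zariski density provides $\gamma\in\gm$ with $g^{-1}\gamma g'$ in the big cell, since only finitely many proper subvarieties have to be avoided. By compactness there is a compact subset $F$ of the big cell, of positive volume, with $\Omega'\subseteq xF$ for all $x\in\Omega'$. Then
\[
\int_Fm(E_1w\cap E_2)\,dw=\int_{E_1}\operatorname{vol}\{w\in F:xw\in E_2\}\,dm(x)\geq m(E_1)m(E_2)\,.
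\]
Choose $w=up\in F$ at which the first integrand is at least its average. \qed\\

\pfof{Theorem \ref{bounded}} We will choose an integer $J$, then integers $0=M_0<M_1<\dots<M_J$, and finally let $R\to\infty$. The constants $C_1,C_2,\dots$ depend on none of these. The constants implicit in $O(1)$, $\ll$ and $\gg$ may depend on $J$ and the $M_j$, but not on $R$.

Take $a,Y,\phi$ from Lemma \ref{short} and put $y:=m(Y)$. Enlarge $\Omega$ so that $m(\Omega)>3/4$. Let $z:=b_{\alpha'}$ for a simple root $\alpha'\neq\alpha$. Then $\rho_L(z)>0$, and $s(z)\leq c_*\rho(z)$ by the choice of $\alpha$. Choose the integer $n\geq0$ with
\begin{align}\label{choice}
\rho_P(a)-\delta R\;\leq\;n\rho_L(z)\;<\;\rho_P(a)-\delta R+\rho_L(z)\,,
\end{align}
and put $q:=az^n$. Then $\rho_L(q)\geq\rho(a)-\delta R$, and so
\begin{align}\label{sizes}
n+|q|\leq C_1R\,,\qquad y\gg e^{-\rho_L(q)}\geq e^{-C_1R}\,.
\end{align}

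\emph{Step 1: the typical segments.} Put $\varepsilon:=c_*\delta/2$. For $1\leq j\leq J$ define
\[
h_j:=z^nb^{(M_j-M_{j-1})R}\,,\qquad
Y_j:=\{x\in\Omega:\ xh_j\in\Omega,\ \ \ell(x,h_j)\leq c_*\rho(h_j)+\varepsilon R\}\,.
\]
Both exponents in $h_j$ are $\ll R$. By subadditivity and Kingman's theorem, applied to $z$ and to $b$, the last condition holds on a set of measure tending to one. Hence $m(Y_j)\geq1/4$ for large $R$.\\

\emph{Step 2: joining the segments.} Let $(g_i,Z_i)$, for $1\leq i\leq2J$, be the sequence
\[
(h_1,Y_1),\ (a,Y),\ (h_2,Y_2),\ (a,Y),\ \dots,\ (h_J,Y_J),\ (a,Y)\,.
\]
Thus $g_i\in A^+$ and $Z_i\cup Z_ig_i\subseteq\Omega$. We define sets $E_i$ by descending induction, each inside a compact set independent of $R$. Let $E_{2J}\subseteq\Omega$ be a fixed set of positive measure on which $f$ is bounded. Given $E_i$, Lemma \ref{glue} provides $u_i\in U^-$ and $p_i\in P_{\min}$ of length $O(1)$ such that
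\[
E_{i-1}:=(Z_ig_iu_ip_i\cap E_i)\,(g_ip_i)^{-1}
\]
has measure $\gg m(Z_i)m(E_i)$. Since $g_iu_ig_i^{-1}$ has length $O(1)$, the set $E_{i-1}\subseteq Z_i\,g_iu_ig_i^{-1}$ again lies in a compact set independent of $R$. Put $E:=E_0$. Then
\begin{align}\label{firstmoment}
m(E)\gg y^J\,.
\end{align}

Let $x\in E_{i-1}$ and write $x=x'g_iu_ig_i^{-1}$ with $x'\in Z_i$. Then $xg_ip_i=x'g_iu_ip_i\in E_i$. Subadditivity and (\ref{lmr}) give $\ell(x,g_ip_i)\leq\ell(x',g_i)+O(1)$. By Proposition \ref{potential}, for almost every such $x$,
\[
f(x)\leq f(xg_ip_i)+\ell(x',g_i)-c_*\rho_P(g_i)+O(1)\,.
\]
A segment $(h_j,Y_j)$ therefore contributes at most $c_*n\rho_L(z)+\varepsilon R+O(1)$, because $\rho_L(b)=0$. A segment $(a,Y)$ contributes at most $-c_*\rho_P(a)+O(1)$. Adding up and using (\ref{choice}), we obtain
\begin{align}\label{deep}
f\leq-J\varepsilon R+O(1)\qquad\text{almost everywhere on }E\,.
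\end{align}

We also record where the shortcuts occur. For $x\in E$ we have
\[
x\,g_1p_1g_2\cdots p_{i-1}g_i\,u_i^{-1}\in Z_ig_i\,.
\]
Moving each $p_l$ to the right replaces it by $a'^{-1}p_la'$ with $a'\in A^+$, which has length $O(1)$. Take $i=2j$. We find elements $w_j$ of length $O(1)$, independent of $x$, with $xq^jb^{M_jR}w_j\in Ya$. With $\phi_j:=w_j\phi$ this gives
\begin{align}\label{majorant}
1_E(x)\leq\prod_{j=1}^J\phi_j(xq^jb^{M_jR})\,,\qquad \int\phi_j\,dm\ll y\,,\qquad\|\phi_j\|_\Lip\ll e^R\,.
\end{align}

\emph{Step 3: correlations.} Let $u\in V\cap B(2)$ and put $\Psi_j(x):=\phi_j(xq^j)\,\phi_j(xuq^j)$. Then $0\leq\Psi_j\leq1$ and $\|\Psi_j\|_\Lip\ll e^{C_2JR}$. Since $b$ commutes with $u$ and $q$, (\ref{majorant}) gives
\[
m(E\cap Eu^{-1})\leq\int\Theta_J\,dm\,,\qquad\text{where}\quad\Theta_j:=\prod_{i\leq j}\big(b^{M_iR}\Psi_i\big)\,.
\]
We have $\|\Theta_{j-1}\|_\Lip\|\Psi_j\|_\Lip\ll\exp\big(JR(C_2J+M_{j-1}|b|)\big)$. By Proposition \ref{gap} $iii)$ and (\ref{sizes}), we can choose $M_1,M_2,\dots,M_J$ in turn, independently of $R$ and $u$, so that
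\[
\Big|\int\Theta_j\,dm-\int\Theta_{j-1}\,dm\int\Psi_j\,dm\Big|\ll y^{2J}\,.
\]
Hence
\begin{align}\label{product}
m(E\cap Eu^{-1})\ll y^{2J}+\prod_{j=1}^J\int\Psi_j\,dm\,.
\end{align}

Now $\int\Psi_j\,dm=\int\phi_j(x)\phi_j(xq^{-j}uq^j)\,dm(x)$. This is always $\ll y$. By Proposition \ref{gap} $iii)$ it is $\ll y^2$ as soon as
\begin{align}\label{far}
|q^{-j}uq^j|\geq C_3R\,,\qquad\text{where}\quad C_3:=(2+2C_1)/\theta\,.
\end{align}
Let $j(u)$ be the largest $j\leq J$ for which (\ref{far}) fails, with $j(u):=0$ if there is none. Then (\ref{product}) gives
\begin{align}\label{corr}
m(E\cap Eu^{-1})\ll y^{2J-j(u)}\,.
\end{align}

\emph{Step 4: the second moment.} The Haar measure of $V\cap B(C_3R)$ in $V$ is at most $e^{C_4R}$. By the definition of $\rho_L$ and (\ref{sizes}), the set where $j(u)=j$ has measure
\[
\ll e^{C_4R}e^{-j\rho_L(q)}\ll e^{C_4R}y^j\,.
\]
Together with (\ref{corr}) this shows that
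\[
\int_{V\cap B(2)}m(E\cap Eu^{-1})\,du\ll e^{C_4R}y^{2J}\,.
\]
Put $\Phi(x):=\int_{V\cap B(1)}1_E(xu)\,du$. Then $\int\Phi^2\,dm\ll e^{C_4R}y^{2J}$, while $\int\Phi\,dm\gg y^J$ by (\ref{firstmoment}). The Cauchy--Schwarz inequality gives
\[
m\{\Phi>0\}\gg e^{-C_4R}\,.
\]
The set $\{\Phi>0\}$ lies in a compact set independent of $R$. Since $V\subseteq P$, Proposition \ref{potential} $i)$ and Fubini's theorem show that the bound (\ref{deep}) holds almost everywhere on it. By Proposition \ref{potential} $iii)$ we conclude that
\[
e^{-C_4R}\ll e^{-\vartheta J\varepsilon R}\,.
\]
The numbers $C_4$, $\vartheta$ and $\varepsilon$ do not depend on $J$. Choosing $J>C_4/(\vartheta\varepsilon)$ and letting $R\to\infty$ gives a contradiction. \qed

\begin{rem}
Step 4 is in the spirit of Kaufman's proof of Marstrand's projection theorem \cite{Ka}. The powers of $z$ create the room needed to spread $E$ along $V$. The maximality of $\alpha$ ensures that this room costs no more than a shortcut gains, and the exponential growth of $\Lambda$ makes the inequality strict. No numerical bound on the spectral gap is needed.
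\end{rem}

\section{Representations with a slowly decaying coefficient}\label{representations}

We now turn to the tool needed when all mean scales vanish. Let $\pi$ be a unitary representation of $\gm$ on a separable Hilbert space $\mathscr H$. The induced representation $\Pi$ of $G$ acts by right translation on the functions $u:G\to\mathscr H$ with $u(\gamma g)=\pi(\gamma)u(g)$ whose pointwise norm lies in $L^2(X)$. We write $\|u\|_p$ for the $L^p(X)$-norm of the pointwise norm.

\begin{thm}\label{extension}
Suppose that $\Pi$ has a unit vector $u_0$ whose coefficient is positive and satisfies $\log\langle\Pi(h)u_0,u_0\rangle=o(|h|)$ as $h\to\infty$. Then some nonzero subrepresentation of $\pi$ extends to a continuous unitary representation of $G$.
\end{thm}

Related substitutes for property (T) in products of groups appear in \cite{Sh}, \cite{BGL}, \cite{DGGHL} and \cite{MY}. The proof below does not depend on them.

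For a symmetric, compactly supported probability measure $\mu$ on $G$, the hypothesis gives $\langle\Pi(\mu)^nu_0,u_0\rangle\geq e^{-o(n)}$, and so $\|\Pi(\mu)\|=1$. If $G$ has a single factor, it has property (T). Then $\Pi$, and hence $\pi$, has a nonzero fixed vector, and we are done.

We may thus write $G=G_1\times G_2$, where $G_1$ and $G_2$ are non-trivial subproducts. Take measures $\mu_i$ on $G_i$ as in Proposition \ref{gap}, with a common constant $\kappa\in(0,1)$ and with supports in a ball $B(t)$. The operators $T_i:=\Pi(\mu_i)$ are commuting positive contractions, and $\|T_1T_2\|=1$.

Let $\eta_n$ be the normalized Haar measure of $G_1\cap B(e^{-(t+1)n})$. The density of $\eta_n\otimes\mu_2$ is at most exponential in $n$. The multiplicity of the map $h\mapsto\gm gh$ on $B(t+1)$ is at most exponential in $r(g)$. By Jensen's inequality there are therefore $C,d>0$ such that, for all $p\geq2$ and all vectors $w$, the continuous function $\Pi(\eta_n)T_2w$ satisfies
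\begin{align}\label{sup}
\|(\Pi(\eta_n)T_2w)(g)\|\leq C\,e^{d(n+r(g))/p}\,\|w\|_p\,.
\end{align}
Choose $p\geq4$ so large that $e^{dr/p}\in L^4(X)$ and $\kappa e^{d/p}<1$. Then choose $\omega\in(\frac12,1)$ with
\[
\omega^p>\kappa^2\qquad\text{and}\qquad\omega>\kappa e^{d/p}\,.
\]
Let $\mathscr V_i$ be the spectral subspace of $T_i$ for $[\omega,1]$. Then $\mathscr V_1$ is $G_2$-invariant, $\mathscr V_2$ is $G_1$-invariant, and $\mathscr V_1\cap\mathscr V_2\neq0$.

\begin{lemma}\label{Lp}
There is $C$ such that $\|u\|_p\leq C\|u\|_2$ for all $u$ in $\mathscr V_1$ or $\mathscr V_2$.
\end{lemma}

\pf Let $u\in\mathscr V_i$ be a unit vector. Write $u=T_i^nu_n$ with $\|u_n\|_2\leq\omega^{-n}$. By Proposition \ref{gap} $i)$,
\[
\|u(g)\|\leq\int\|u_n(gh)\|\,d\mu_i^{*n}(h)\leq\omega^{-n}\big(1+|\psi_n(g)|\big)\,,
\]
where $\psi_n\in L^2_0(X)$ has norm at most $\kappa^n$. So $\|u(g)\|>2\omega^{-n}$ only on a set of measure at most $\kappa^{2n}$. The claim follows because $\sum_n\omega^{-pn}\kappa^{2n}<\infty$. \qed

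\begin{lemma}\label{constant}
If $u\in\mathscr V_1$ and $w\in\mathscr V_2$, then $\langle u(g),w(g)\rangle$ is almost everywhere constant.
\end{lemma}

\pf By density of the $G_1$-smooth vectors in $\mathscr V_2$, we may assume that $\|\Pi(h)w-w\|_2\leq C|h|$ for $h\in G_1$. In this proof the constants $C$ do not depend on $n$.

Write $u=T_1^nu_n$ with $u_n\in\mathscr V_1$ and $\|u_n\|_2\leq C\omega^{-n}$. Since $T_2$ is invertible on $\mathscr V_2$, (\ref{sup}) and Lemma \ref{Lp} give
\[
\|(\Pi(\eta_n)w')(g)\|\leq Ce^{d(n+r(g))/p}\|w'\|_2\qquad\text{for all }w'\in\mathscr V_2\,.
\]
We can therefore define $\zeta_n:X\to\mathscr V_2$ by
\[
\langle\zeta_n(\gm g),w'\rangle=\langle u_n(g),(\Pi(\eta_n)w')(g)\rangle\,.
\]
By H\"older's inequality and Lemma \ref{Lp},
\[
\|\zeta_n\|_{L^2(X,\mathscr V_2)}\leq Ce^{dn/p}\,\|e^{dr/p}\|_4\,\|u_n\|_4\leq Ce^{dn/p}\omega^{-n}\,.
\]

We have
\[
\langle u(g),w(g)\rangle=\int\big\langle u_n(gh),(\Pi(h^{-1})w)(gh)\big\rangle\,d\mu_1^{*n}(h)\,.
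\]
Here $|h|\leq tn$. By (\ref{conj}), the vector $\Pi(h^{-1})w$ is within $Ce^{-n}$ of $\Pi(\eta_n)\Pi(h^{-1})w$. Up to an error of $L^1$-norm at most $C(e\omega)^{-n}$, our function is thus equal to
\[
x\longmapsto\Big\langle\int\Pi(h)\zeta_n(xh)\,d\mu_1^{*n}(h)\,,\,w\Big\rangle\,.
\]
Apply Proposition \ref{gap} $i)$ with $\tau$ the representation of $G_1$ on $\mathscr V_2$. It shows that the last function is within $C(\kappa e^{d/p}/\omega)^n$ of a constant in $L^2(X)$. Both errors tend to zero. \qed\\

\pfof{Theorem \ref{extension}} Let $0\neq u\in\mathscr V_1\cap\mathscr V_2$. It is a continuous function, being in the range of $T_1T_2$. For $h=h_1h_2$ with $h_i\in G_i$, apply Lemma \ref{constant} to $\Pi(h_2)u\in\mathscr V_1$ and $\Pi(h_1^{-1})u\in\mathscr V_2$. We obtain
\[
\langle u(gh),u(g)\rangle=\langle\Pi(h)u,u\rangle\qquad\text{for all }g,h\in G\,.
\]
Hence $\Pi(g)u\mapsto u(g)$ extends to an isometry from the closed $G$-invariant subspace generated by $u$ into $\mathscr H$. It is $\gm$-equivariant, because $u(\gamma g)=\pi(\gamma)u(g)$. Its image is the required subrepresentation. \qed

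\section{The Margulis--Zimmer conjecture}\label{conjecture}

We can now prove our main result. In its statement $S$ may be infinite.

\begin{thm}\label{main}
Let $\G$ be a simply connected, absolutely almost simple group over a global field $k$, and let $S\supseteq V_\infty$ be a set of places satisfying (\ref{rank}). If $k$ has positive characteristic, assume that $\operatorname{rank}_{k_v}\G\neq1$ for all $v\in S$. Then every infinite Hecke subgroup $\Lambda$ of an $S$-arithmetic group $\gm\subseteq\G(k)$ is $S'$-arithmetic for some $V_\infty\subseteq S'\subseteq S$.
\end{thm}

The identity component of the Zariski closure of $\Lambda$ is non-trivial and normalized by $\gm$. Hence $\Lambda$ is Zariski dense.

\subsection{Finite sets of places}

Assume that $S$ is finite. Let $I_0\subseteq I$ be the set of places at which $\Lambda$ is bounded, and put $G_0:=\prod_{v\in I_0}G_v$. We have $I_0\neq I$, because $\Lambda$ is infinite and discrete.

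In positive characteristic we replace $S$ by $S\setminus I_0$ and intersect $\gm$ and $\Lambda$ with $\G(\OO_{S\setminus I_0})$. This preserves Standing Assumption \ref{standing} and changes $\Lambda$ only by finite index. So in that case we may assume that $I_0$ is empty.

\begin{lemma}\label{openclosure}
The places in $I_0$ are non-archimedean, and the closure of $\Lambda$ in $G_0$ is open.
\end{lemma}

\pf We may assume that $k$ is a number field. Let $l$ be a place of $\mathbb Q$ below some place of $I_0$. The closure of $\Lambda$ in $\prod_{v\in I_0,\,v|l}G_v$ is a compact Lie group over $\mathbb Q_l$. Its Lie algebra is invariant under the dense subgroup $\gm$, so it is an ideal. It projects non-trivially to each simple summand, since $\Lambda$ is infinite and embeds in each $G_v$. Hence this closure is open. For $l=\infty$ that is impossible, as the groups $G_v$ are connected and non-compact. Finally, a closed subgroup of a finite product of pro-$l$ groups, for distinct primes $l$, is the product of its projections. Applying this to a finite index subgroup of $\Lambda$ finishes the proof. \qed\\

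Let $H$ be the closure of the image of $\gm$ in $\operatorname{Sym}(\gm/\Lambda)\times G_0$, where the first factor has the topology of pointwise convergence. This is a variant of the Schlichting completion of $(\gm,\Lambda)$. The closure $\overline\Lambda$ is compact. It is also the stabilizer in $H$ of the coset $\Lambda$, so it is open. Thus $H$ is second countable, totally disconnected and locally compact. By Lemma \ref{openclosure} the projection $\pr:H\to G_0$ is open, and it is surjective since its image is dense.

Put $N_0:=\ker(\pr)$, and let $\gm_1\subseteq\gm$ be the preimage of the open subgroup $N_0\overline\Lambda$. Then $\gm_1$ is $(S\setminus I_0)$-arithmetic, and
\begin{align}\label{index}
[\gm_1:\Lambda]=[N_0\overline\Lambda:\overline\Lambda]\,.
\end{align}
It is therefore enough to prove that $N_0$ is compact.

The group $\gm_1$ is finitely generated: this holds for all $S$-arithmetic groups with finite $S$ in characteristic zero, and otherwise $\gm_1=\gm$. So $N_0\overline\Lambda$ and its cocompact subgroup $N_0$ are compactly generated. We apply the previous sections to the conjugation action of $\gm$ on
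\[
N:=N_0/\Rad(N_0)\,,
\]
with $K$ the image of $N_0\cap\overline\Lambda$. This action extends continuously to $H$, and $\Lambda$ leaves $K$ invariant.

\begin{lemma}\label{zero}
We have $\bar\ell(h)=o(|h|)$ as $h\to\infty$ in $G$.
\end{lemma}

\pf First let $\alpha$ be a simple root of $G_v$ with $v\in I_0$. The subgroup $Q_g$ of Theorem \ref{limit} depends only on $g_v$, because $P$ contains the other factors. Given $n\in N_0$, choose $\gamma_i\in\gm$ converging to $n$ in $H$. Then $\gamma_i\to1$ in $G_v$, so $Q_{\gamma_ig}\to Q_g$ locally in measure. On the other hand $Q_{\gamma_ig}=\gamma_iQ_g$ converges everywhere to the conjugate of $Q_g$ by $n$.

Using a countable dense subset of $N_0$, we see that $Q_g$ is normal in $N$ for almost every $g$. It is also locally elliptic, hence trivial. By Theorem \ref{limit} $iii)$, $s(b_\alpha)=0$.

If $c_*$ were positive, it would therefore be attained at a place where $\Lambda$ is unbounded. This contradicts Theorem \ref{bounded}. So $s(b_\alpha)=0$ for all $\alpha$. The claim follows from $G=DA^+D$ and the subadditivity of $\bar\ell$. \qed

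\begin{lemma}\label{discrete}
The group $N$ is discrete.
\end{lemma}

\pf Normalize the Haar measure of $N$ so that $K$ has mass one, and let $\pi$ be the representation of $H$ on $L^2(N)$ by conjugation. In the representation induced from $\gm$, consider the unit vector $u_0(g):=1_{K_g}$. By Jensen's inequality,
\[
\langle\Pi(h)u_0,u_0\rangle=\int e^{-\ell(x,h)}\,dm(x)\geq e^{-\bar\ell(h)}\,.
\]
By Lemma \ref{zero} and Theorem \ref{extension}, the action of $\gm$ on some nonzero closed invariant subspace $\mathscr H_0\subseteq L^2(N)$ extends to $G$. This subspace is also $H$-invariant, by density. So it contains a unit vector $\xi$ fixed by an open subgroup of $H$, and hence by a finite index subgroup $\Lambda'\subseteq\Lambda$.

Decompose $\mathscr H_0$ into $G$-invariant summands on which each $G_v$ either acts trivially or has no nonzero fixed vector. By the Howe--Moore theorem, $\xi$ is fixed by $G_v$ whenever $\Lambda'$ is unbounded in $G_v$, that is, for all $v\notin I_0$. It is then also fixed by the closure $U$ of $\Lambda'$ in $G_0$, which is open. So every element of $\gm$ which projects into $U$ fixes $\xi$. These elements are dense in $\pr^{-1}(U)\supseteq N_0$. Thus $\xi$ is invariant under conjugation by $N$.

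The function $\varphi(n):=\operatorname{Re}\langle\reg_N(n)\xi,\xi\rangle$ is therefore a continuous class function vanishing at infinity. The set $\{\varphi=1\}$ is a compact normal subgroup, so it is trivial. By compactness, $\{\varphi\geq1-\varepsilon\}\subseteq K$ for small $\varepsilon>0$. This invariant neighbourhood of the identity generates a compact open normal subgroup, which is again trivial. \qed

\begin{lemma}\label{compact}
The group $N_0$ is compact.
\end{lemma}

\pf The group $N$ is a finitely generated discrete normal subgroup of $H/\Rad(N_0)$. Its centralizer $H'$ in that group is therefore open and normal. The preimage $\gm'\subseteq\gm$ of $H'$ is normal and contains a finite index subgroup of $\Lambda$. By the normal subgroup theorem $\gm'$ has finite index, and so has $H'$. It follows that $H'$ maps onto $G_0$. We obtain a central extension
\[
1\longrightarrow Z\longrightarrow H'\longrightarrow G_0\longrightarrow1\,,
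\]
where $Z:=N\cap H'$ is a finitely generated abelian group of finite index in $N$.

Suppose that $Z$ is infinite, and choose a nonzero homomorphism $Z\to\mathbb R$. The extension has a continuous section, since the groups are totally disconnected. The continuous cohomology group $H^2_c(G_0,\mathbb R)$ vanishes \cite[Chapter X]{BW}. Hence our homomorphism extends continuously to $H'$. It is then nonzero on the dense image of $\gm'$, which contradicts the finiteness of the abelianization of $\gm'$.

So $N$ is finite, and hence trivial. Thus $N_0$ is locally elliptic and compactly generated, which means that it is compact. \qed

\subsection{Arbitrary sets of places}

The remaining reduction is a known argument about groups containing an arithmetic group (see \cite{LZ}, \cite{SW}). We include it for completeness.\\

\pfof{Theorem \ref{main}} For finite $S$ the theorem follows from Lemma \ref{compact} and (\ref{index}). In general we may assume that $\Lambda\subseteq\G(\OO_S)$, by passing to a finite index subgroup.

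The group $\Lambda$ has an element of infinite order. Otherwise it would have only finitely many traces in a non-trivial absolutely irreducible representation of $\G$ over a finite extension of $k$. Its image would then be finite, contrary to Zariski density. So $\Lambda_1:=\Lambda\cap\G(\OO_{S_1})$ is infinite for some finite $S_1\subseteq S$ which contains $V_\infty$ and satisfies (\ref{rank}). It is a Hecke subgroup of $\gm\cap\G(\OO_{S_1})$. By the finite case it is $T$-arithmetic for some $T\subseteq S_1$, and $T$ contains an isotropic place.

Let $\mathbb A^T$ be the ring of adeles away from $T$. Let $O$ and $O_1$ be the closures of $\Lambda$ and $\Lambda_1$ in $\G(\mathbb A^T)$. By strong approximation $O_1$ is compact and open. Hence $\G(k)\cap O=(\G(k)\cap O_1)\Lambda$. Since $\Lambda_1$ has finite index in $\G(k)\cap O_1$, the group $\Lambda$ has finite index in $\G(k)\cap O$.

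Proper open subgroups of $\G(k_v)$ are compact \cite{Pr}. If the projection of $O$ to $\G(k_v)$ is not compact, it is therefore onto. In that case $O\cap\G(k_v)$ is open and normal in $\G(k_v)$, so it is the whole group. Let $S'\subseteq S$ consist of $T$ and all such places. Then $O$ is the preimage of an open subgroup $O'\subseteq\G(\mathbb A^{S'})$ all of whose projections are compact. For almost all $v$ the projection contains $\G(\OO_v)$ and this group is maximal compact. Hence $O'$ is compact, and $\G(k)\cap O$ is $S'$-arithmetic. \qed

\begin{cor}\label{lattices}
Let $\gm$ be one of the following:
\begin{itemize}
\item[i)] a lattice in $\mathbf H(F)$, where $F$ is any local field and $\mathbf H$ is an absolutely almost simple group of $F$-rank at least two;
\item[ii)] an irreducible lattice in a connected semisimple Lie group with finite centre, no compact factors and real rank at least two.
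\end{itemize}
Then every Hecke subgroup of $\gm$ is finite or of finite index. Every homomorphism from $\gm$ to a totally disconnected locally compact group either has relatively compact image, or has finite kernel and discrete image.
\end{cor}

\pf We use the arithmeticity theorem of Margulis, completed by Venkataramana in positive characteristic \cite[Chapter IX]{Ma}. Up to finite index and finite normal subgroups, $\gm$ is a group as in Theorem \ref{main} for which $I$ is a single place or consists of archimedean places. Its $S'$-arithmetic subgroups are then finite or of finite index. For the last claim, apply the first to the preimage of a compact open subgroup. \qed

\begin{ex}
The Hamilton quaternions of norm one with coefficients in $\mathbb Z[1/15]$ form a cocompact lattice in $SL_2(\mathbb Q_3)\times SL_2(\mathbb Q_5)$. By Theorem \ref{main} it has exactly four commensurability classes of Hecke subgroups. They correspond to the rings $\mathbb Z$, $\mathbb Z[1/3]$, $\mathbb Z[1/5]$ and $\mathbb Z[1/15]$.
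\end{ex}

\section{Towards places of rank one in positive characteristic}\label{towards}

Theorem \ref{main} does not cover function fields when $S$ contains a place of rank one. We used the exclusion of such places twice: to obtain Proposition \ref{gap} from property (T), and to reduce to the case $I_0=\emptyset$. Without that reduction one needs a replacement for Lemma \ref{openclosure}. One also loses the compact generation of $N_0$, because $\gm_1$ may be a group like $SL_2(\mathbb F_q[t])$, which is not finitely generated.

\begin{open}
Does Theorem \ref{main} hold over function fields under the sole hypothesis (\ref{rank})?
\end{open}

\end{document}
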